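\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\chG}{\check G}
\newcommand{\chS}{\check S}
\newcommand{\chX}{\check X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\AS}{\mathscr A}
\newcommand{\ulk}{\underline{k}}
\newcommand{\ulW}{\underline{W}}
\newcommand{\Zbar}{\overline{\cZ}}
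\newcommand{\Zgen}{\cZ^{\mathrm{gen}}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Dmod}{Dmod}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\LocG}{\Loc_{\chG}}
\newcommand{\LocX}{\Loc^{\chX}_{\chG}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
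\numberwithin{equation}{subsection}

\title{Geometric Langlands duality for horospherical periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group and let $\chX$ be a quasi-affine horospherical variety for its dual group, possibly singular. We prove that the de Rham geometric Langlands equivalence identifies the $L$-sheaf of $\chX$ with an explicit period sheaf, compatibly with the filtrations by orbits. The three examples of Feng and Wang are special cases. In particular, we solve the extension problem left open by their main theorem and prove their conjecture on the singular Rankin--Selberg period.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The unfolding of a Rankin--Selberg integral usually ends with the integral of a Whittaker function over a torus. The Casselman--Shalika formula turns this into an Euler product, whose local factor is a sum of characters of the dual group over a monoid of dominant weights. On the way one drops the degenerate Fourier coefficients, since they vanish on cusp forms. A statement about sheaves on all of $\Bun_G$ has to keep these terms and to say how they are attached to the main one. We do this for every reductive group and every finitely generated normal monoid of dominant weights.

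\subsection{Relative Langlands duality}

Let $C$ be a smooth connected projective complex curve of genus $g$, and let $G$ be a connected reductive group. By \cite{GLC} there is an equivalence
\[
\LL_G\colon \Dmod(\Bun_G)\xrightarrow{\sim}\IndCoh_{\Nilp}(\LocG).
\]

\subsubsection{The duality conjecture}
Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} attach a period sheaf $\cP_X$ on $\Bun_G$ to a $G$-space $X$, which may carry a Whittaker twist. To a $\chG$-space $\chX$ they attach the $L$-sheaf
\[
\cL_{\chX}=p_*\omega_{\LocX},\qquad p\colon \LocX=\Map(C_{\mathrm{dR}},\chX/\chG)\to\LocG .
\]
For suitable dual pairs of smooth spaces, their Conjecture 12.1.1 predicts that the two objects correspond, after normalization. As in \cite{FW}, we regard $\cL_{\chX}$ as an object of $\IndCoh_{\Nilp}$ by applying the right adjoint to the inclusion into $\IndCoh$.

\subsubsection{Earlier work}
Feng and Wang \cite{FW} treat the Tate period, the Hecke period, and a singular Rankin--Selberg period for $\GL_2\times\GL_2$. In each case $\chX$ has two orbits. Their main theorem puts $\cP_X$ and $\cL_{\chX}$ in exact triangles and matches the outer terms. They match the middle terms in the Tate case, and they formulate the corresponding statement in the singular case as a conjecture \cite[\S8.1]{FW}.

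Takaya and Lin \cite{TL} study the analogues of the first two examples over a non-archimedean local field. K.~Chen and Z.~Wang \cite{CW} prove the geometric Gross--Prasad conjecture over a component of the locus of irreducible local systems. At the level of functions, singular examples are studied by E.~Chen and Venkatesh \cite{CV}, and E.~Chen \cite{Chen} establishes a numerical duality for affine toric varieties, with an order-reversing matching of orbits.

\subsection{Results}\label{ssec:results}

In all three examples of \cite{FW}, the variety $\chX$ is \emph{horospherical}: it is normal, and has a dense orbit whose stabilizers contain maximal unipotent subgroups. We treat this class in general. Fix a Borel subgroup $B=TN$ of $G$, with simple roots $\alpha_i$.

\subsubsection{Spectral period sheaf}
By \cite{VP}, affine horospherical $\chG$-varieties correspond to pairs $(\Lambda,\sigma)$. Here $\Lambda\subset X_*(T)$ is a subgroup, and $\sigma\subset\Lambda_{\mathbf R}$ is a full-dimensional rational polyhedral cone of dominant elements. The variety is
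\[
\chX=\Spec R,\qquad R=\bigoplus_{\gamma\in\Lambda_\sigma}V_\gamma,\qquad \Lambda_\sigma=\Lambda\cap\sigma,
\]
where $V_\gamma$ is the irreducible representation of highest weight $\gamma$ and the multiplication is the Cartan product. The orbits $\chX_\tau$ are indexed by the faces $\tau$ of $\sigma$. The functions in $V_\gamma$ vanish on $\chX_\tau$ exactly when $\gamma\notin\tau$.

Call a set $\Sigma$ of faces \emph{convex} if it contains every face lying between two of its members. Then $\chX_\Sigma=\bigcup_{\tau\in\Sigma}\chX_\tau$ is locally closed. A flat section stays in a single orbit, so $\Sigma$ defines a locally closed subset of $\LocX$. Let $\cL_\Sigma$ be the direct image of $\omega_{\LocX}$ with supports in this subset. If $\chX_\Sigma$ is open, then $\cL_\Sigma=\cL_{\chX_\Sigma}$. Every quasi-affine horospherical variety occurs in this way, as an open subset of its affinization.

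We grade $R$ by putting $V_\gamma$ in degree $-\gamma$. This gives a decomposition $\cL_\Sigma=\bigoplus_{\lambda\in\Lambda}\cL^\lambda_\Sigma$.

\subsubsection{Automorphic period sheaf}
Let $S$ be the torus with cocharacter lattice $\Lambda$. The map $\iota\colon S\to T$ has finite kernel. Let $\Lambda_\sigma^\vee$ be the monoid of characters of $S$ that are nonnegative on $\sigma$, and let $Y=\Spec\mathbf C[\Lambda_\sigma^\vee]$ be the associated toric variety. Each $\alpha_i$ restricts to an element of $\Lambda_\sigma^\vee$, so $Y$ parametrizes a family of additive characters of $N$. The space dual to $\chX$ is
\[
X=G\times^{N\rtimes S}Y,
\]
twisted by this family. (If $\iota$ is not injective, the quotient is taken as a stack.) Its period sheaf is defined as follows.

Let $\cM$ be the classical stack of maps $C\to Y/S$. A point is an $S$-bundle $\cF_S$ together with sections $s_m$ of the line bundles $\cF_S^m$, for $m\in\Lambda_\sigma^\vee$, such that $s_0=1$ and $s_{m+m'}=s_ms_{m'}$. Put
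\[
\cF_T=\Omega_C^{\check\rho}\otimes\iota(\cF_S)^{-1},\qquad
\cZ=\Bun_G^X=\cM\times_{\Bun_T}\Bun_B\xrightarrow{\ \pi\ }\Bun_G .
\]
A point of $\cZ$ has extension classes $e_i\in H^1(C,\Omega_C\otimes\cF_S^{-\alpha_i})$. Serre duality gives a function
\[
\ev=\sum_i\langle s_{\alpha_i},e_i\rangle\colon\cZ\to\A^1 .
\]
Let $\cM_\tau\subset\cM$ be the locus where $s_m$ is nonzero exactly when $m|_\tau=0$. Write $\cM_\Sigma^\lambda$ for the part of $\bigcup_{\tau\in\Sigma}\cM_\tau$ where $\cF_S$ has degree $\lambda$, and $\cZ_\Sigma^\lambda$ for its preimage in $\cZ$. With $\AS$ the exponential $D$-module, set
\begin{equation}\label{eq:period}
\cP_\Sigma^\lambda=(\pi|_{\cZ_\Sigma^\lambda})_!\ev^*\AS\,[c_G+\langle2\rho,\lambda\rangle],\qquad
c_G=(g-1)\bigl(\dim G+\dim N-\langle2\rho,2\check\rho\rangle\bigr).
\end{equation}
Put $\cP_\Sigma=\bigoplus_\lambda\cP_\Sigma^\lambda$. When $\Sigma$ is the set of all faces, we write $\cP_X$.

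\subsubsection{Duality}

\begin{thm}\label{thm:main}
For every connected reductive group $G$ and every affine horospherical $\chG$-variety $\chX$, there is an isomorphism
\[
\LL_G(\cP_X)\cong\cL_{\chX}\quad\text{in }\IndCoh_{\Nilp}(\LocG).
\]
More precisely, $\LL_G(\cP_\Sigma^\lambda)\cong\cL_\Sigma^\lambda$ for every convex set of faces $\Sigma$ and every $\lambda\in\Lambda$. These isomorphisms take the excision triangles of the $\cP_\Sigma$ to the local cohomology triangles of the $\cL_\Sigma$.
\end{thm}

There is no restriction on the genus, on the singularities of $\chX$, or on the number of orbits. Figure~\ref{fig} lists some cases. For tori, the theorem is a sheaf-theoretic form of the duality of \cite{Chen}.

\begin{figure}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
 & $\chG$ & $\chX$ & $Y$\\
\hline
Tate & $\GL_1$ & $\A^1$ & $\A^1$\\
Hecke & $\GL_2$ & $\A^2$ & $\A^1$\\
singular Rankin--Selberg & $\GL_2\times\GL_2$ & $(\A^2\otimes\A^2)^{\mathrm{rank}\le1}$ & $\A^1$\\
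highest weight cone & any & cone over $\chG/\check P$ & $\A^1$\\
toric & a torus & any affine toric variety & the dual toric variety\\
basic affine space & any & $\Spec\cO(\chG/\check N)$ & given by the dominant cone\\
\hline
\end{tabular}
\caption{Some cases of Theorem~\ref{thm:main}.}\label{fig}
\end{figure}

A Fourier transform along $Y=\A^1$ converts $\cP_X$ into the homogeneous periods of \cite{FW}. This gives both statements left open there, with the predicted shifts.

\begin{thm}\label{thm:FW}
\begin{enumerate}
\item Let $\cP_{\mathrm{Hecke}}$ be the $!$-direct image of the constant sheaf under the map $\Bun_{\GL_1}\to\Bun_{\GL_2}$ sending $L$ to $\Omega_C^{1/2}\oplus(L\otimes\Omega_C^{-1/2})$. Then
\[
\LL_G\bigl(\cP_{\mathrm{Hecke}}[5(g-1)]\bigr)\cong\bigoplus_{d\in\Z}\cL^d_{\A^2}[d],
\]
where linear functions on $\A^2$ have degree $-1$.
\item Let $\cP_{\mathrm{sRS}}$ be the $!$-direct image of the constant sheaf from the stack of rank two bundles $E$ with a subbundle $\Omega_C^{1/2}\hookrightarrow E$, under $E\mapsto(E,E)$. Then
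\[
\LL_G\bigl(\cP_{\mathrm{sRS}}[8(g-1)]\bigr)\cong\cL_{(\A^2\otimes\A^2)^{\mathrm{rank}\le1}} .
\]
\end{enumerate}
\end{thm}

Every affine spherical variety degenerates to a horospherical one. This yields a Fourier expansion for the automorphic counterpart of its $L$-sheaf.

\begin{thm}\label{thm:spherical}
Let $\chX'$ be any affine spherical $\chG$-variety, with weight monoid $\Lambda_\sigma$. Then $\LL_G^{-1}(\cL_{\chX'})$ has a complete and exhaustive increasing $\Z$-filtration whose $n$th graded piece is $\bigoplus_{\langle2\rho,\lambda\rangle=-n}\cP_X^\lambda$.
\end{thm}

\begin{remark}
When $\chX'$ is not horospherical, we do not identify the extensions in Theorem~\ref{thm:spherical} in automorphic terms. So we do not prove the conjecture of \cite{BZSV} for such varieties. All our results are in the de Rham setting.
\end{remark}

\subsection{Methods}

\subsubsection{Completion}
We never compute an extension class. Instead we make $\cP_X$ a module over $R$, acting by Hecke operators at a point of $C$. The $L$-sheaf is tautologically such a module. We show that both modules are determined by their local cohomology along the closed orbit of $\chX$. This is a stratified form of the equivalence between torsion modules and complete modules \cite{DwG}. The two local cohomology modules are matched by factorization homology and the Casselman--Shalika formula. This step follows \cite{FW}, except that we also keep track of the module structure.

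The action of $R$ is a Drinfeld--Pl\"ucker structure in the sense of Raskin and Gaitsgory \cite{Gai17}. Families of degenerating characters of $N$ appear in the extended Whittaker category of \cite{Gai15,Ber19}.

\subsubsection{Cohomological estimates}
Completeness comes from an estimate. Two adjacent strata of $\cM$ together form a family of affine spaces whose dimension grows with the degree. Artin vanishing and the amplitude bound of \cite{GLC} then push their joint contribution into high cohomological degrees. This use of large affine spaces is related in spirit to \cite{Ber21}, and the amplitude bound is also applied to period sheaves in \cite{CW}. The proof does not appeal to the compatibility of $\LL_G$ with Eisenstein series.

\section{Notation and conventions}

\subsection{Groups and curves}
We work over $k=\mathbf C$. Fix a point $x\in C$, a square root $\Omega_C^{1/2}$, and a pinning $\psi_i\colon N\to\G_a$. The sums of the positive roots and of the positive coroots of $G$ are $2\rho$ and $2\check\rho$, and $\Omega_C^{\check\rho}=(2\check\rho)(\Omega_C^{1/2})$. A grading by $\Lambda$ is the same as an action of the dual torus $\chS$. Graded components are written as superscripts.

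\subsection{Categories and sheaves}
Categories are DG categories and functors are derived. We write $\sC^\Lambda$ for the category of $\Lambda$-graded objects of $\sC$. A \emph{finite extension} of some objects is an object with a finite filtration having them as graded pieces.

Stalks of holonomic complexes are $*$-stalks. The constant sheaf $\ulk$ and the exponential $\AS$ have stalks in degree $0$. Thus on a smooth variety of dimension $d$, their $*$-pullbacks lie in degree $d$ for the $t$-structure on $D$-modules. We omit Tate twists and parity, so the twist $\langle n\rangle$ of \cite{FW} is our $[n]$.

\subsection{Cones}\label{ssec:pointed}
It suffices to prove Theorem~\ref{thm:main} when $\sigma$ contains no line. In general, split $\Lambda$ so that $\sigma=\mathbf R^a\times\sigma_1$ with $\sigma_1$ containing no line, and put $\sigma'=\mathbf R_{\ge0}^a\times\sigma_1$. The faces of $\sigma$ correspond to the faces of $\sigma'$ containing $\mathbf R_{\ge0}^a$. The variety $\chX$ is the corresponding open subset of the variety attached to $\sigma'$, and $\cM$ is the corresponding closed substack. So each pair $(\cP_\Sigma,\cL_\Sigma)$ for $\sigma$ is also such a pair for $\sigma'$.

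In \S\S\ref{sec:completion}--\ref{sec:horo} we assume that $\sigma$ contains no line. Then $0$ is a face, and $\chX_0$ is a fixed point. Fix $h\colon\Lambda\to\Z$ linear and positive on $\sigma\setminus0$.

\part{Tools}

\section{Local cohomology and completion}\label{sec:completion}

\subsection{Torsion, local and complete modules}
Let $\sC$ be a presentable category with an action of $\Rep(\chG)$, and let $\sC_R$ be the category of $R$-modules in $\sC^\Lambda$. The category $\QCoh(\chX/(\chG\times\chS))$ acts on $\sC_R$. For convex $\Sigma$, let $\Gamma_\Sigma$ be the action of the local cohomology complex of $\cO_{\chX}$ with supports in $\chX_\Sigma$. We have $\Gamma_\Sigma\Gamma_{\Sigma'}=\Gamma_{\Sigma\cap\Sigma'}$. If $\chX_{\Sigma'}$ is closed in $\chX_\Sigma$, there is an exact triangle
\[
\Gamma_{\Sigma'}\to\Gamma_\Sigma\to\Gamma_{\Sigma\setminus\Sigma'} .
\]
These functors commute with continuous $\Rep(\chG)$-linear functors.

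For $\gamma\in\Lambda_\sigma$, put $L_\gamma=\Gamma_{\{\tau\,:\,\gamma\in\tau\}}$. This is localization away from the zero locus of $V_\gamma$. A module $\cN$ is \emph{$\gamma$-torsion} if $L_\gamma\cN=0$, and \emph{$\gamma$-local} if $\cN\xrightarrow{\sim}L_\gamma\cN$. It is \emph{$\gamma$-complete} if $\RHom(\cN',\cN)=0$ for every $\gamma$-local $\cN'$.

We say that $\cN$ is \emph{supported on $\tau$} if it is $\gamma$-local for all $\gamma\in\tau$ and $\gamma$-torsion for all $\gamma\notin\tau$. In that case $\Gamma_{\tau'}\cN=0$ for $\tau'\ne\tau$. Indeed, for $\gamma$ lying in exactly one of the two faces, $\Gamma_{\tau'}\cN=\Gamma_{\tau'}L_\gamma\cN=0$.

A \emph{gauge} on $\sC$ is a full subcategory $\sC^{\ge0}$ with the following two properties. It is closed under limits, extensions and the action of finite-dimensional representations. The subcategories $\sC^{\ge m}=\sC^{\ge0}[-m]$ have zero intersection. A sequence of objects \emph{tends to zero} if each $\sC^{\ge m}$ contains all but finitely many of them.

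\begin{lemma}\label{lem:criteria}
Let $\cN\in\sC_R$, let $\gamma\in\Lambda_\sigma\setminus0$, and put $Q=\Sym V_\gamma$.
\begin{enumerate}
\item If for each $\lambda$ we have $\cN^{\lambda-n\gamma}=0$ for $n\gg0$, then $\cN$ is $\gamma$-torsion.
\item If $\iHom_Q(k,\cN)=0$, then $\cN$ is $\gamma$-local.
\item If $\sC$ has a gauge and for each $\lambda$ the sequence $(\cN^{\lambda+n\gamma})_{n\ge0}$ tends to zero, then $\cN$ is $\gamma$-complete.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fm\subset Q$ be the augmentation ideal. The $Q$-modules $\fm^n$ are perfect, and
\[
L_\gamma\cN=\colim_n\iHom_Q(\fm^n,\cN).
\]
Hence the right adjoint of $L_\gamma$ is $\cN\mapsto\lim_n\fm^n\otimes_Q\cN$. The minimal resolution of $\fm^n$ is equivariant and linear. Its terms are $Q\otimes W_{n,i}$ for $0\le i<\dim V_\gamma$, where $W_{n,i}$ is a finite-dimensional representation of degree $-(n+i)\gamma$.

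So $\iHom_Q(\fm^n,\cN)^\lambda$ is a finite extension of the objects $W_{n,i}^*\otimes\cN^{\lambda-(n+i)\gamma}[-i]$, which gives (1). In (2), the hypothesis implies $\iHom_Q(Q/\fm^n,\cN)=0$ for all $n$. In (3), the object $(\fm^n\otimes_Q\cN)^\lambda$ is a finite extension of the objects $W_{n,i}\otimes\cN^{\lambda+(n+i)\gamma}[i]$, so it tends to zero. Its limit over $n$ lies in every $\sC^{\ge m}$ and therefore vanishes.
\end{proof}

\subsection{Extension of isomorphisms}
An \emph{adjacent triple} $(\tau,\tau',\gamma)$ consists of a face $\tau'$, a face $\tau\subset\tau'$ of codimension one, and an element $\gamma\in\Lambda\cap(\tau'\setminus\tau)$.

\begin{prop}\label{prop:rigid}
Let $\cP,\cL\in\sC_R$. Assume that:
\begin{enumerate}
\item $\cL$ is $\gamma$-complete for every $\gamma\in\Lambda_\sigma\setminus0$;
\item $\Gamma_{\{\tau,\tau'\}}\cP$ and $\Gamma_{\{\tau,\tau'\}}\cL$ are $\gamma$-complete for every adjacent triple $(\tau,\tau',\gamma)$.
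\end{enumerate}
Then every isomorphism $\Gamma_0\cP\cong\Gamma_0\cL$ in $\sC_R$ extends uniquely to an isomorphism $\cP\cong\cL$.
\end{prop}

\begin{proof}
The cone of $\Gamma_0\cP\to\cP$ is a finite extension of the $\Gamma_\tau\cP$ with $\tau\ne0$. Each of these is $\gamma$-local for some $\gamma\neq0$. By (1), the map $\Gamma_0\cP\cong\Gamma_0\cL\to\cL$ extends uniquely to $\cP\to\cL$. Let $\cK$ be the cone of the extension.

We show that $\Gamma_{\tau'}\cK=0$ by induction on $\dim\tau'$. The case $\tau'=0$ holds by construction. Otherwise choose an adjacent triple $(\tau,\tau',\gamma)$. By induction $\Gamma_{\{\tau,\tau'\}}\cK=\Gamma_{\tau'}\cK$. The left side is $\gamma$-complete by (2), and the right side is $\gamma$-local. So both vanish.
\end{proof}

\section{Factorization homology}

\subsection{The Ran category}
Let $\sH=\Rep(\chG\times\chS)_{\Ran}$ be the de Rham version of the rigid symmetric monoidal category of \cite[\S11]{AGKRRV}; see also \cite[\S4.2]{Gai15}. It is generated by objects $[\ulW,\cK]$, where $\ulW=(W_j)_{j\in J}$ is a finite family of representations and $\cK\in\Dmod(C^J)$. The product takes the disjoint union of families and the exterior product of sheaves. If $\cK$ is a direct image from a diagonal, one may pass to that diagonal and tensor the corresponding $W_j$.

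For finite-dimensional $W_j$, the dual of $[\ulW,\omega_{C^J}]$ is $[\ulW^*,\ulk]$. For $y\in C$, the skyscraper sheaf at $y$ gives a symmetric monoidal functor $W\mapsto W_y$. Finally there is a symmetric monoidal functor
\[
\Loc^{\mathrm{spec}}\colon\sH\to\QCoh(\LocG)^\Lambda .
\]
It twists $\ulW$ by the universal $\chG$-local system and the trivial $\chS$-local system, tensors with $\cK$, and takes de Rham cohomology.

\subsection{The algebra attached to $\chX$}\label{ssec:algebra}
The commutative factorization algebra of $R$ defines a commutative algebra $\fA=\bigoplus_{\mu\in\Lambda_\sigma}\fA^{-\mu}$ in $\sH$. We use its presentation by twisted arrows \cite[\S2]{Gai17}:
\begin{equation}\label{eq:fact}
\fA^{-\mu}=\colim_{I\twoheadrightarrow J,\ (\gamma_i)}
\Bigl[\Bigl(\bigotimes_{i\mapsto j}V_{\gamma_i}\Bigr)_{j\in J},\ \omega_{C^J}\Bigr].
\end{equation}
Here $I$ is a finite set, possibly empty, and the labels $\gamma_i\in\Lambda_\sigma\setminus0$ have sum $\mu$. A morphism from $I\twoheadrightarrow J$ to $I'\twoheadrightarrow J'$ is a factorization $I\twoheadrightarrow I'\twoheadrightarrow J'\twoheadrightarrow J$ under which the labels add. It acts by the multiplication of $R$ and by the trace map for the diagonal $C^J\to C^{J'}$. The product of $\fA$ is induced by disjoint union.

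For fixed $\mu$, the index category is equivalent to a finite category in which all endomorphisms are invertible. In characteristic zero, limits and colimits over such a category are built from finitely many cones and direct summands. So they commute with all exact $k$-linear functors. In particular $\fA^{-\mu}$ is dualizable, and its dual $\fE^\mu$ is the limit of the duals of the terms of \eqref{eq:fact}. We put $\fE^\mu=0$ for $\mu\notin\Lambda_\sigma$.

Replacing $C$ in \eqref{eq:fact} by a finite subset $C'$ gives the algebra $\bigotimes_{y\in C'}R_y$, with a map to $\fA$. Taking $C'=\{x\}$, every $\fA$-module becomes an $R$-module.

The factorization homology of a commutative algebra is the algebra of functions on the derived space of flat sections of its spectrum. Indeed, both compute the left adjoint of pullback to $C$ on commutative algebras; see \cite[\S4.6.1]{BD} and \cite[\S4.2]{FW}. Thus
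\begin{equation}\label{eq:A}
A:=\Loc^{\mathrm{spec}}(\fA)\cong p_*\cO_{\LocX},
\end{equation}
and $R_x\to\fA$ corresponds to evaluation of sections at $x$.

\subsection{Modules}
Call a graded $\fA$-module $\cN$ \emph{cofree} if the map $\cN^\mu\to\fE^\mu\star\cN^0$ adjoint to the action is an isomorphism for every $\mu\in\Lambda$. Equivalently, the natural map of modules from $\cN$ to the coinduced module $\iHom(\fA,\cN^0)$ is an isomorphism. A cofree module is therefore determined by $\cN^0$. We use the same term for $A$-modules.

The following standard fact takes care of higher coherences.

\begin{lemma}\label{lem:discrete}
Let $\delta_a$ be objects of a presentable $\sH$-module category. Suppose that $\RHom(\fA^{\otimes n}\star\delta_a,\delta_b)$ lies in degrees $\ge0$ for all $a,b$ and all $n\ge0$. Then every unital associative action of $\fA$ on $\delta_a$ in the homotopy category lifts uniquely to a module structure. The space of module maps between two such modules is discrete, and consists of the maps that commute with the actions in the homotopy category.
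\end{lemma}

\begin{proof}
A module structure is an algebra map from $\fA$ to the internal endomorphism algebra of $\delta_a$. The bar resolution of $\fA$ by free algebras writes the space of such maps as a totalization of products of the spaces $\Map(\fA^{\otimes n}\star\delta_a,\delta_a)$. These are discrete, so the totalization is an equalizer of sets. The bar resolution of a module gives the second assertion in the same way.
\end{proof}

\section{Geometric Langlands equivalence}

\subsection{Compatibilities}
We normalize $\LL_G$ as in \cite[\S5]{FW}. The following properties are established in \cite{GLC}.
\begin{enumerate}
\item[(L1)] The functor $\LL_G$ is an equivalence.
\item[(L2)] It intertwines the Hecke action of $\Rep(\chG)_{\Ran}$ with the action through $\Loc^{\mathrm{spec}}$.
\item[(L3)] Let $\mathscr W$ be the Whittaker sheaf, that is, the $!$-direct image of $\ev^*\AS$ from the fiber of $\Bun_B$ over $\Omega_C^{\check\rho}$. Then $\LL_G(\mathscr W[c_G])\cong\omega_{\LocG}$.
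\item[(L4)] There is a constant $c$ such that the composite of $\LL_G$ with $\IndCoh_{\Nilp}\to\QCoh$ sends $\Dmod(\Bun_G)^{\ge0}$ into $\QCoh(\LocG)^{\ge-c}$. This is \cite[I, Theorem 2.1.2]{GLC}.
\end{enumerate}
Passing from the normalization of \cite{GLC} to that of \cite{FW} affects (L4) only through the value of $c$. In (L2), a character $\mu$ of a dual torus acts at $y$ by direct image along $\cF\mapsto\cF(\mu y)$, and the standard representation of $\GL_n$ acts by upper modifications.

\subsection{Cohomological bounds}
From now on $\sC=\IndCoh_{\Nilp}(\LocG)$, with $\Rep(\chG)$ acting at $x$. Let $\sC^{\ge0}$ consist of the objects receiving no nonzero maps from $\sC\cap\IndCoh(\LocG)^{<0}$. This is a gauge, because $\sC$ is generated by coherent complexes \cite{AG}. The right adjoint $\IndCoh(\LocG)\to\sC$ is continuous and $\QCoh(\LocG)$-linear, and it sends $\IndCoh(\LocG)^{\ge m}$ into $\sC^{\ge m}$.

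\begin{lemma}\label{lem:artin}
Let $Z$ be a smooth affine variety of dimension $d$, with maps $f\colon Z\to\Bun_G$ and $\phi\colon Z\to\A^1$. Then $\LL_G(f_!\phi^*\AS)\in\sC^{\ge d-c}$.
\end{lemma}

\begin{proof}
The stack $\Bun_G$ has affine diagonal, so $f$ is affine. By Artin vanishing, $f_!\phi^*\AS$ lies in degrees $\ge d$. It is compact because $f^!$ is continuous. By (L1) its image is compact, hence a coherent complex. By (L4) this complex lies in degrees $\ge d-c$.
\end{proof}

Period sheaves need not be compact, because of torus stabilizers. The next lemma lets us remove these.

\begin{lemma}\label{lem:torus}
Let $f\colon Z\to\Bun_G$ be a map with Deligne--Mumford fibers from a stack of finite type with affine stabilizers. Let $\cK$ be a bounded holonomic complex on $Z$, and let $b\colon Z'\to Z$ be a $\G_m^r$-torsor. If $\LL_G(f_!b_!b^*\cK)\in\sC^{\ge m}$, then $\LL_G(f_!\cK)\in\sC^{\ge m-r}$.
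\end{lemma}

\begin{proof}
By induction we may assume $r=1$. Put $\cN=f_!\cK$. The first Chern class of the torsor gives a map $u\colon\cN[-2]\to\cN$ with cone $f_!b_!b^*\cK[1]$. The cone of $u^n$ is a finite extension of the objects $\cone(u)[-2a]$ with $0\le a<n$. So $\LL_G$ sends it into $\sC^{\ge m-1}$.

By the hypothesis on the fibers, $\cN$ is bounded on each quasi-compact open substack \cite[\S10]{DG13}. The category $\Dmod(\Bun_G)$ is generated by $!$-extensions of bounded complexes from such substacks \cite{DG15}. Testing against these gives $\lim_n\cN[-2n]=0$. Hence $\cN=\lim_n\cone(u^n)$. The equivalence $\LL_G$ preserves this limit, and $\sC^{\ge m-1}$ is closed under limits.
\end{proof}

\part{Periods}

\section{Horospherical periods}\label{sec:horo}

\subsection{Setup}
We keep the notation of \S\ref{ssec:results}, with $\sigma$ containing no line, and write $\cL=\cL_{\chX}$. Our aim is to apply Proposition~\ref{prop:rigid} to $\LL_G(\cP_X)$ and $\cL$.

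\subsection{Spectral side}\label{ssec:spectral}
The stack $\LocG$ is quasi-compact and quasi-smooth \cite[\S10]{AG}. The map $p$ is affine and almost of finite type. So $\cL$ is a graded $A$-module that is bounded below, and its cohomology sheaves are finitely generated over $H^0(A)$, locally on $\LocG$.

Evaluation at $x$ is a closed embedding on classical truncations. To see this, embed $\chX$ in a representation; the flat sections of a family of flat vector bundles form a closed linear subscheme of the fiber at $x$. Thus $H^0(A)$ is generated by $R$, and
\begin{equation}\label{eq:fg}
\text{each $H^i(\cL)$ is locally a finitely generated graded module over $H^0(\cO_{\LocG})\otimes R$.}
\end{equation}
The projection formula gives $\Gamma_\Sigma\cL=\cL_\Sigma$. All the ind-coherent sheaves in this subsection are bounded below. We may therefore compute with them in $\QCoh$, before projecting to $\sC$.

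\subsubsection{Closed stratum}

\begin{prop}\label{prop:spec-cofree}
The $R$-module $\Gamma_0\cL$ underlies the cofree $A$-module with degree zero part $\omega_{\LocG}$.
\end{prop}

\begin{proof}
Write $\cO=\cO_{\LocG}=A^0$. The object $\iHom_A(\cO,\cL)$ is the $!$-restriction of $\omega_{\LocX}$ to the zero section. It is therefore $\omega_{\LocG}$, in degree $0\in\Lambda$. Consider the quotients $A_n=\bigoplus_{h(\mu)\le n}A^{-\mu}$ of $A$, and put
\[
\cJ=\colim_n\iHom_A(A_n,\cL).
\]
The fiber of $A_n\to A_{n-1}$ is the sum of the connective perfect complexes $A^{-\mu}$ with $h(\mu)=n$, on which $A$ acts through $\cO$. Restriction to these summands gives isomorphisms $\cJ^\mu\cong(A^{-\mu})^\vee\otimes\omega_{\LocG}$, which are adjoint to the action maps. So $\cJ$ is cofree and bounded below.

By Lemma~\ref{lem:criteria}(1), the map $\cJ\to\cL$ factors through $\Gamma_0\cL$. Let $\cK$ be the cone of $\cJ\to\Gamma_0\cL$. The functor $\iHom_A(\cO,-)$ sends both $\cJ$ and $\Gamma_0\cL$ to $\omega_{\LocG}$, and both identifications are induced by the term $n=0$ of the colimit. Hence $\iHom_A(\cO,\cK)=0$.

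The complex $\cK$ is bounded below, and its cohomology is torsion for the augmentation ideal of $R$. If $\cK$ were nonzero, its lowest cohomology sheaf would have a nonzero local section killed by this ideal. That section would be killed by the augmentation ideal of $H^0(A)$, contradicting $\iHom_A(\cO,\cK)=0$.
\end{proof}

\subsubsection{Adjacent strata}

\begin{prop}\label{prop:spec-complete}
In $\sC_R$, the module $\cL$ is $\gamma$-complete for all $\gamma\in\Lambda_\sigma\setminus0$. The module $\Gamma_{\{\tau,\tau'\}}\cL$ is $\gamma$-complete for every adjacent triple $(\tau,\tau',\gamma)$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:criteria}(3). It suffices to show that each cohomology sheaf of the module in question vanishes in degree $\lambda+n\gamma$ for $n\gg0$. We check this on an affine chart of $\LocG$, with ring of functions $\cO$. Let $M$ be a cohomology module of $\cL$ on the chart. By \eqref{eq:fg}, the function $h$ is bounded above on the degrees of $M$. This proves the first assertion.

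For the second, choose $m,m'\in\Lambda_\sigma^\vee$ whose zero sets in $\sigma$ are $\tau$ and $\tau'$. Placing $V_\mu$ in degree $\langle m',\mu\rangle$ gives $R$ a nonnegative grading. Its degree zero part is $R'=\bigoplus_{\mu\in\tau'}V_\mu$, and its irrelevant ideal $\mathfrak p$ defines the closure of $\chX_{\tau'}$. By Serre's finiteness theorem, each component of $H^a_{\mathfrak p}(M)$ for this grading is finitely generated over $\cO\otimes R'$. Since $\langle m',\gamma\rangle=0$, all the degrees $\lambda+n\gamma$ belong to one such component $M'$. By finite generation, $m$ is bounded above on the degrees of $M'$.

Choose $\nu\in\Lambda$ in the relative interior of $\tau$. Then $\Gamma_{\{\tau,\tau'\}}$ is local cohomology along $\mathfrak p$ followed by $L_\nu$. The latter is computed by the \v Cech complex of a basis of $V_\nu$. This changes degrees only by multiples of $\nu$, on which $m$ and $m'$ vanish. As $\langle m,\gamma\rangle>0$, the complex $L_\nu M'$ is zero in degree $\lambda+n\gamma$ for $n\gg0$. Only finitely many pairs $(M,a)$ contribute to a given cohomology sheaf of $\Gamma_{\{\tau,\tau'\}}\cL$, so the assertion follows.
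\end{proof}

\subsection{Automorphic side}

\subsubsection{Drinfeld's compactification}
Let $\Zgen$ be the prestack classifying bundles $\cF_G,\cF_S$ on $C$ together with the following data, defined only generically on $C$:
\begin{itemize}
\item sections $s=(s_m)$, as in the definition of $\cM$;
\item a reduction of $\cF_G$ to $B$, with induced $T$-bundle identified with $\cF_T=\Omega_C^{\check\rho}\otimes\iota(\cF_S)^{-1}$.
\end{itemize}
See \cite[\S5]{Gai15} for prestacks of generic data. The reduction is recorded by rational maps $\kappa^\xi\colon\cF_T^\xi\dashrightarrow\cV^\xi_{\cF_G}$ satisfying the Pl\"ucker relations. Here $\cV^\xi$ is the irreducible representation of $G$ of highest weight $\xi$.

Regularity of all the $s_m$ and $\kappa^\xi$ is a closed condition. It defines the algebraic stack $\Zbar=\cM\times_{\Bun_T}\overline{\Bun}_B$, and we regard $\Dmod(\Zbar)$ as a full subcategory of $\Dmod(\Zgen)$. The stack $\cZ$ is the open locus in $\Zbar$ where $\kappa$ has no zeros. Write $\Zbar_\tau$ for the preimage of $\cM_\tau$. Define $\delta_\Sigma\in\Dmod(\Zbar)$ by requiring that, in degree $\lambda$,
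\[
\delta_\Sigma^\lambda=\text{the $!$-extension from $\cZ_\Sigma^\lambda$ of }\ev^*\AS[\langle2\rho,\lambda\rangle].
\]

Modifying $(\cF_G,\cF_S)$ at finitely many points does not affect generic data. So $\sH$ acts on $\Dmod(\Zgen)$ by Hecke operators. Pullback along $\pi=(\cF_G,\deg\cF_S)\colon\Zgen\to\Bun_G\times\Lambda$ is $\sH$-linear. Since $\sH$ is generated by dualizable objects, the domain of the partially defined left adjoint $\pi_!$ is stable under $\sH$, and $\pi_!$ is $\sH$-linear on it. By definition,
\[
\pi_!\delta_\Sigma[c_G]=\cP_\Sigma\in\Dmod(\Bun_G)^\Lambda .
\]

\subsubsection{Hecke operators}
Let $\gamma\in\Lambda_\sigma$. Call a finite-dimensional representation $W$ of $\chG\times\chS$ \emph{positive of degree $\gamma$} if $\chS$ acts by $\gamma$ and each $\check T$-weight is $-\gamma$ plus a sum of positive coroots of $G$. Write $W^\low$ for its weight space of weight $-\gamma$. The representation $V_\gamma^*$ is positive. Tensor products and summands of positive representations are positive, and $(-)^\low$ is multiplicative.

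Evaluation at a point of the open orbit of $\chX$ fixed by the opposite maximal unipotent subgroup gives basis vectors $v_\gamma\in(V_\gamma^*)^\low$. The dual of multiplication sends $v_{\gamma+\gamma'}$ to $v_\gamma\otimes v_{\gamma'}$.

Let $\ulW=(W_j)_{j\in J}$ be positive of degrees $\gamma_j$. To $(y_j)\in C^J$ attach the divisor $D=\sum\gamma_jy_j$. The Satake sheaf $\cS_{\ulW}$ is supported on modifications $z\rightsquigarrow z'$ with
\begin{equation}\label{eq:bound}
\cF_S'=\cF_S(D),\qquad \cV^\xi_{\cF_G}(-\langle\xi,D\rangle)\subset\cV^\xi_{\cF_G'}\quad\text{for all }\xi .
\end{equation}
Hence if $z\in\Zbar_\tau$, then $z'\in\Zbar_\tau$, and $\kappa'$ vanishes wherever $\kappa$ does. So $[\ulW,\ulk]$ preserves holonomic complexes on $\Zbar$. It acts on them by $*$-pullback from $z$, tensor product with $\cS_{\ulW}$, and proper direct image to $z'$.

Let $z'\in\Zbar$, and suppose that $s'$ is \emph{divisible by $D$}, meaning that it is regular for $\cF_S'(-D)$. There is then a distinguished modification $r_D(z')\rightsquigarrow z'$. Take the $B$-bundle obtained by saturating $\kappa'$. If its $T$-bundle is $\mathcal T$, it is a torsor under the twisted group $N_{\mathcal T}$. Push it out along $N_{\mathcal T}\to N_{\mathcal T(D)}$, which is regular because $D$ is dominant. Together with $(\cF_S'(-D),s')$, this defines $r_D(z')\in\Zbar$.

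The operation $r_D$ does not change the zeros of $\kappa$. It satisfies $r_Dr_{D'}=r_{D+D'}$, and on $\cZ$ it preserves $\ev$. We need two further facts, both from \cite{MV}.
\begin{enumerate}
\item[(H1)] Along the modifications $r_D(z')\rightsquigarrow z'$, the sheaf $\cS_{\ulW}$ is constant with fiber $\bigl(\bigotimes_jW_j^\low\bigr)[\langle2\rho,\sum\gamma_j\rangle]$. This identification is compatible with convolution and fusion.
\item[(H2)] Suppose that $\kappa'$ has no zeros on the support of $D$, and that $z\rightsquigarrow z'$ lies in the support of $\cS_{\ulW}$, with $z\in\Zbar$. Then $s'$ is divisible by $D$ and $z=r_D(z')$.
\end{enumerate}
For (H1), these modifications lie in the open stratum of the Schubert variety of type $D$. The stalk there is the lowest-degree part of the total cohomology, and total cohomology is the fiber functor of the Satake equivalence. For (H2), by \eqref{eq:bound} the maps $\kappa$ have no zeros on the support of $D$ either. Thus $z$ lies in the smallest semi-infinite orbit that meets the Schubert variety, and the intersection is a single point \cite[Theorem 3.2]{MV}.

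\subsubsection{Module structure}

\begin{prop}\label{prop:module}
Each $\delta_\Sigma$ is naturally an $\fA$-module, and the excision triangles among the $\delta_\Sigma$ are triangles of $\fA$-modules.
\end{prop}

\begin{proof}
Let $\ulW$ be positive. Let $\cZ'\subset\cZ\times C^J$ be the closed locus where $s$ is divisible by $D$. Write $\ulk_\Sigma$ for the extension by zero to $\cZ'$ of the constant sheaf on the preimage of $\cM_\Sigma$.

The object $\delta_{\Sigma'}$ is a $!$-extension from $\cZ$. So maps from it to $[\ulW,\ulk]\star\delta_\Sigma$ can be computed on $\cZ$, where (H1) and (H2) describe the target. The shifts and the factors $\ev^*\AS$ on the two sides cancel, and we get
\begin{equation}\label{eq:hom}
\RHom\bigl(\delta_{\Sigma'},[\ulW,\ulk]\star\delta_\Sigma\bigr)\cong
\RHom_{\cZ'}(\ulk_{\Sigma'},\ulk_\Sigma)\otimes\bigotimes_jW_j^\low .
\end{equation}
The right side lies in degrees $\ge0$, because $\ulk_{\Sigma'}$ and $\ulk_\Sigma$ are ordinary constructible sheaves.

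By \eqref{eq:fact} and duality, $\RHom(\fA^{\otimes n}\star\delta_{\Sigma'},\delta_\Sigma)$ is a limit of complexes of the form \eqref{eq:hom}. It therefore lies in degrees $\ge0$, and its $H^0$ is the limit of their groups $H^0$. So maps can be defined, and identities between maps can be checked, term by term.

For $\Sigma'=\Sigma$ and the term of \eqref{eq:fact} with labels $(\gamma_i)$, take the element
\begin{equation}\label{eq:action}
\mathrm{id}\otimes\bigotimes_{i\in I}v_{\gamma_i}
\end{equation}
of \eqref{eq:hom}. By (H1) and the multiplicativity of the $v_\gamma$, these elements are compatible with the transition maps. They define a map $\fA\star\delta_\Sigma\to\delta_\Sigma$. It is unital. It is associative because $r_Dr_{D'}=r_{D+D'}$ and (H1) is compatible with convolution. It commutes with the excision maps, since these are induced by the maps between the sheaves $\ulk_\Sigma$.

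Now apply Lemma~\ref{lem:discrete}. Since the mapping spaces are discrete, the null-homotopies in the excision triangles lift as well.
\end{proof}

\subsubsection{Open stratum}
The points of $\cM_0^\mu$ are the divisors $\sum\mu_yy$ with $\mu_y\in\Lambda_\sigma$ and $\sum\mu_y=\mu$. In particular $\cM_0^0$ is a point. Put $\Psi=\delta_0^0$, so that $\pi_!\Psi=\mathscr W$.

We use the geometric Casselman--Shalika formula in the following form. For distinct points $y$, the stalks of
\begin{equation}\label{eq:CS}
\Bigl(\bigotimes_y(V^*_{\mu_y})_y\Bigr)\star\Psi
\end{equation}
vanish at every point where $\kappa$ has a zero. This follows from \cite[Theorem 1]{FGV}, since each stalk is a tensor product, over the points $y$, of the local cohomology groups computed there. Compare also \cite[Theorem 4]{FGV}.

\begin{prop}\label{prop:aut-cofree}
The $\fA$-module $\delta_0$ is cofree.
\end{prop}

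\begin{proof}
We must show that $\delta_0^\mu\to\fE^\mu\star\Psi$ is an isomorphism. Both sides are holonomic and have zero stalks outside $\Zbar_0$. So we may restrict to the fiber over a divisor $\sum_{y\in C'}\mu_yy$ with finite support $C'$.

Consider a term of \eqref{eq:fact}. Its labels are nonzero and $\sigma$ contains no line. Hence any point of $C^J$ that gives our divisor lies in $(C')^J$. By proper base change, restriction from $C^J$ to $(C')^J$ is an isomorphism on the fiber.

Passing to the limit, we may replace $\fE^\mu$ by the dual of the degree $-\mu$ part of $\bigotimes_{y\in C'}R_y$. Only one summand of this contributes to the fiber, and it gives \eqref{eq:CS}. On the open part $\cZ$ of the fiber, the map from $\delta_0^\mu$ to \eqref{eq:CS} is an isomorphism by \eqref{eq:action}. On the complement both sides vanish.
\end{proof}

\subsubsection{Boundary strata}

\begin{prop}\label{prop:support}
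The $R$-module $\delta_\tau$ is supported on $\tau$.
\end{prop}

\begin{proof}
Choose $m\in\Lambda_\sigma^\vee$ whose zero set in $\sigma$ is $\tau$. On $\cM_\tau^\lambda$ the section $s_m$ is nonzero, which forces $\langle m,\lambda\rangle\ge0$. By Lemma~\ref{lem:criteria}(1), the module $\delta_\tau$ is $\gamma$-torsion for $\gamma\notin\tau$.

Now let $\gamma\in\Lambda\cap\tau$ be nonzero. Put $V=V_\gamma$, $Q=\Sym V$ and $d=\langle2\rho,\gamma\rangle$. By Lemma~\ref{lem:criteria}(2), it suffices to show that $\cK=\iHom_Q(k,\delta_\tau)$ vanishes. The Koszul resolution writes the $Q$-module $\cK$ as a finite extension of the modules $(\wedge^iV^*)_x\star\delta_\tau[-i]$. In particular $\cK$ is holonomic, with zero stalks outside $\Zbar_\tau$.

\emph{Step 1: a map of stalks.} Fix a $k$-point $z$ of $\Zbar_\tau$. Every $m$ with $s_m\neq0$ vanishes on $\gamma$. So $s$ is divisible by $\gamma y$ for all $y\in C$, and the points $z_y=r_{\gamma y}(z)$ form a family over $C$. For a $Q$-module $\cN$ that is holonomic on $\Zbar$, consider
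\[
u_\cN\colon\cN_z\to(V^*_x\star\cN)_z\to\cN_{z_x}[d].
\]
The first arrow is adjoint to the action. The second is restriction from the fiber of the Hecke correspondence to its point $z_x$.

The map $u_\cN$ is natural in $\cN$. It is zero for $\cN=\cK$, on which $Q$ acts through $k$. We will show that it is an isomorphism for $\cN=W_x\star\delta_\tau$ with $W$ positive. It is then an isomorphism for $\cK$ too, which gives $\cK_z=0$.

Fix such an $\cN$. If $\kappa$ has a zero outside $x$, both stalks vanish. So we assume that it has no zero outside $x$.

\emph{Step 2: moving the point.} The map $[V,\omega_C]\to\fA$ gives a family of maps $a_y\colon\delta_\tau\to V_y^*\star\delta_\tau$ for $y\in C$. We obtain a map of complexes on $C$ whose stalk at $y$ is
\begin{equation}\label{eq:family}
\cN_z\xrightarrow{W_x\star a_y}(W_x\star V_y^*\star\delta_\tau)_z\cong(V_y^*\star\cN)_z\to\cN_{z_y}[d].
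\end{equation}
At $y=x$ this is $u_\cN$, because the commutativity constraint is defined by fusion.

For $y\ne x$, it is an isomorphism. The last arrow is one by (H2). For the first arrow, consider the open locus of $\Zbar$ where $\kappa$ has no zero at $y$. On this locus $a_y$ is an isomorphism: on $\cZ_\tau$ this follows from \eqref{eq:action}, and elsewhere both sides vanish by (H2). The locus contains $z$, and the condition defining it is unaffected by modifications at $x$.

The source of \eqref{eq:family} is constant on $C$. It remains to show that the target is lisse on $C$. The cone is then lisse and generically zero, hence zero at $x$.

\emph{Step 3: the target is lisse.} Let $\cF_B^y$ be the saturated $B$-bundle of $z_y$. Trivialize it on the formal disc at $x$. The sources in $\cZ$ of modifications at $x$ with target $z_y$ then form the intersection of a Schubert variety with a semi-infinite orbit. Neither depends on $y$. Up to a fixed shift, $\cN_{z_y}$ is the compactly supported cohomology of $\cS_W\otimes\ev^*\AS$ on this intersection.

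The section $s_{\alpha_i}$ is zero unless $\alpha_i|_\tau=0$. So $\ev$ depends only on these remaining sections and on the bundle induced along the surjection
\[
B\to B_\tau=\prod_{\alpha_i|_\tau=0}(\G_m\ltimes\G_a)
\]
given by the $\alpha_i$ and $\psi_i$. These roots vanish on $\gamma$. Hence the $B_\tau$-bundle induced by $\cF_B^y$, together with the sections $s_{\alpha_i}$, is canonically independent of $y$.

Fix a trivialization of this $B_\tau$-bundle on the disc. Since $B\to B_\tau$ is smooth and surjective, it lifts to a trivialization of $\cF_B^y$, \'etale locally in $y$. With this choice the function $\ev$ is also independent of $y$. So the target of \eqref{eq:family} is \'etale locally constant.
\end{proof}

\subsubsection{Adjacent strata}

\begin{prop}\label{prop:estimate}
Let $(\tau,\tau',\gamma)$ be an adjacent triple, let $\Sigma=\{\tau,\tau'\}$, and let $\lambda\in\Lambda$. There is a constant $c'$ such that
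\[
\LL_G(\cP_\Sigma^{\lambda+n\gamma})\in\sC^{\ge n-c'}\qquad\text{for all }n\ge0 .
\]
\end{prop}

\begin{proof}
Put $\lambda_n=\lambda+n\gamma$. All moduli spaces below are taken in degree $\lambda_n$ and with their reduced structure, and $O(1)$ denotes a quantity bounded independently of $n$. A tilde indicates that we add a trivialization of $\cF_S$ at $x$. Thus $\widetilde\cM_\Sigma$ is a scheme of finite type.

The map $\cZ\to\Bun_G$ has Deligne--Mumford fibers, since $\iota$ has finite kernel. By Lemma~\ref{lem:torus}, it suffices to prove the bound for the $!$-direct image of $\ev^*\AS[\langle2\rho,\lambda_n\rangle]$ from $\widetilde\cZ_\Sigma$.

\emph{Step 1: a family of affine spaces.} Replacing $s_m$ by zero whenever $m|_{\tau'}\ne0$ defines a map
\[
q\colon\widetilde\cM_\Sigma\to\widetilde\cM_{\tau'} .
\]
It is affine. Indeed, the same formula defines a map from the closed subscheme $\{s_m=0\text{ for }m\notin\tau^\perp\}$ of $\widetilde\cM$ to the analogous subscheme for $\tau'$. Both are affine over the moduli scheme of framed $S$-bundles, and $q$ is the base change of this map to $\widetilde\cM_{\tau'}$.

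We claim that the reduced fibers of $q$ are affine spaces of dimension at least $n-O(1)$. The group of characters $\tau^\perp/\tau'^\perp$ is infinite cyclic. Choose a lift $m_0$ of the generator that is positive on $\tau'\setminus\tau$. After adding a large multiple of an element of $\Lambda_\sigma^\vee$ with zero set $\tau'$, we may assume $m_0\in\Lambda_\sigma^\vee$.

Choose finitely many generators of the monoid $\Lambda_\sigma^\vee\cap\tau^\perp$, including $m_0$. Write each as $m=am_0+m'$ with $a\ge0$ and $m'\in\tau'^\perp$. The monoid $\Lambda_\sigma^\vee\cap\tau'^\perp$ generates $\tau'^\perp$. So a point of $\widetilde\cM_{\tau'}$ determines nonzero rational sections $s_{m'}$. Their polar divisors have degree $O(1)$, since $\gamma$ pairs to zero with $\tau'^\perp$.

A point of the fiber of $q$ is determined by $f=s_{m_0}$, through the formula $s_m=f^as_{m'}$. The only condition on $f$ is that these finitely many sections be regular. This says that $f\in H^0(C,\cF_S^{m_0}(-F))$ for an effective divisor $F$ of degree $O(1)$. Since $\langle m_0,\gamma\rangle\ge1$, the claim follows from Riemann--Roch.

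By generic flatness and Noetherian induction, we can stratify $\widetilde\cM_{\tau'}$ by smooth affine varieties over which the reduced preimage under $q$ is flat with reduced fibers, hence smooth. These preimages stratify $\widetilde\cM_\Sigma$ by smooth affine varieties of dimension at least $n-O(1)$.

\emph{Step 2: the unipotent directions.} Since $\gamma$ is dominant, the degree of $\cF_T^\alpha$ does not increase with $n$, for any positive root $\alpha$. So there is an integer $e\ge0$, independent of $n$, such that all the line bundles $\cF_T^\alpha(-ex)$ have negative degree.

Let $\widehat\cZ\to\widetilde\cZ_\Sigma$ classify trivializations of the $N_{\cF_T}$-torsor over the divisor $ex$. This is a tower of affine space bundles of relative dimension $e\dim N$. Replacing $\widetilde\cZ_\Sigma$ by $\widehat\cZ$ therefore changes our direct image only by the shift $[-2e\dim N]$.

Filter $N$ by a central series whose quotients are the root groups. This writes $\widehat\cZ\to\widetilde\cM_\Sigma$ as a tower of torsors under the vector bundles $H^1(C,\cF_T^\alpha(-ex))$. So this map is smooth and affine, of relative dimension $\langle2\rho,\lambda_n\rangle+O(1)$.

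By Step 1, the scheme $\widehat\cZ$ is stratified by smooth affine varieties of dimension at least $n+\langle2\rho,\lambda_n\rangle-O(1)$. Our direct image is a finite extension of the $!$-direct images from the strata. Lemma~\ref{lem:artin}, together with the shift by $\langle2\rho,\lambda_n\rangle$, places the image of each under $\LL_G$ in $\sC^{\ge n-O(1)}$.
\end{proof}

\subsection{Comparison}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \S\ref{ssec:pointed} we may assume that $\sigma$ contains no line. By Proposition~\ref{prop:module}, (L2) and \eqref{eq:A}, the objects $\LL_G(\cP_\Sigma)$ are graded $A$-modules. We regard them in $\sC_R$, and put $\cP=\LL_G(\cP_X)$.

Excision writes $\LL_G(\cP_\Sigma)$ as a finite extension of the modules $\LL_G(\cP_\tau)$ with $\tau\in\Sigma$. By Proposition~\ref{prop:support}, the latter is supported on $\tau$. Applying the functors $\Gamma_\Sigma$ to the excision triangles therefore gives
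\begin{equation}\label{eq:match}
\Gamma_\Sigma\cP\cong\LL_G(\cP_\Sigma),
\end{equation}
and identifies the excision triangles with the local cohomology triangles of $\cP$.

By Proposition~\ref{prop:aut-cofree} and (L3), the module $\Gamma_0\cP$ underlies the cofree $A$-module with degree zero part $\omega_{\LocG}$. By Proposition~\ref{prop:spec-cofree}, so does $\Gamma_0\cL$. Hence $\Gamma_0\cP\cong\Gamma_0\cL$ in $\sC_R$.

Proposition~\ref{prop:spec-complete} verifies the hypotheses of Proposition~\ref{prop:rigid} on $\cL$. The hypothesis on $\cP$ follows from \eqref{eq:match}, Proposition~\ref{prop:estimate} and Lemma~\ref{lem:criteria}(3). We obtain an isomorphism $\cP\cong\cL$ of graded $R$-modules. Applying $\Gamma_\Sigma$ gives the remaining assertions.
\end{proof}

\section{Hecke and singular Rankin--Selberg periods}

\subsection{Setup}
Let $\gamma$ be a noncentral coweight with $\langle\alpha_i,\gamma\rangle\in\{0,1\}$ for all $i$. Take $\Lambda=\Z\gamma$ and $\sigma=\mathbf R_{\ge0}\gamma$. Then $\chX$ is the cone of highest weight vectors in $V_\gamma^*$, and $\cM$ classifies a line bundle $L$ with a section $s$. Write $d=\deg L$. Put
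\[
\psi^{(1)}=\sum_{\langle\alpha_i,\gamma\rangle=1}\psi_i,\qquad N_1=\ker\psi^{(1)},\qquad H=N_1\rtimes\gamma(\G_m).
\]
The group $N_1$ is normalized by $\gamma$ and $2\check\rho$, so it can be twisted by $\Omega_C^{\check\rho}\otimes\gamma(L)^{-1}$. Let $\Bun_H^\Omega$ classify $L$ together with a torsor under this twisted group. The simple roots vanishing on $\gamma$ define a function $\ev_0=\sum e_i$ on this stack. Let $\cP_H^d$ be the $!$-direct image to $\Bun_G$ of $\ev_0^*\AS$ from its degree $d$ part.

\subsection{Unfolding}

\begin{cor}\label{cor:homog}
For every $d\in\Z$,
\[
\LL_G\bigl(\cP_H^d[c_G+2(g-1)]\bigr)\cong\cL_{\chX}^{d\gamma}\bigl[(2-\langle2\rho,\gamma\rangle)d\bigr].
\]
\end{cor}

\begin{proof}
We unfold as in \cite[\S7.3]{FW}. Over $\Bun_{\GL_1}^d$, the stack $\cM$ underlies the derived vector bundle $R\Gamma(C,L)$, of virtual rank $r=d+1-g$. Its dual $\mathcal E$ is the stack of $\Omega_C\otimes L^{-1}$-torsors. The character $\psi^{(1)}$ defines a map
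\[
\epsilon\colon\Bun_{\GL_1}\times_{\Bun_T}\Bun_B\to\mathcal E .
\]
The pullback of the zero section along $\epsilon$ is $\Bun_H^\Omega$, and $\ev=\ev_0+\langle s,\epsilon\rangle$.

By derived Fourier analysis (\cite[\S6]{FYZ}, \cite[\S3]{FW}), the $!$-direct image to $\mathcal E$ of the exponential of the pairing is the $!$-direct image of $\ulk[-2r]$ from the zero section. Base change and \eqref{eq:period} give
\[
\cP_X^{d\gamma}\cong\cP_H^d\bigl[c_G+\langle2\rho,\gamma\rangle d-2(d+1-g)\bigr].
\]
Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Comparison}

\begin{proof}[Proof of Theorem~\ref{thm:FW}]
Take $G=\GL_2^n$, and let $\gamma$ be $(0,-1)$ in each factor. Then $\chX$ is the cone of pure tensors in $(\A^2)^{\otimes n}$. We have $c_G=3n(g-1)$ and $\langle2\rho,\gamma\rangle=n$. Corollary~\ref{cor:homog} reads
\[
\LL_G\bigl(\cP_H^d[(3n+2)(g-1)]\bigr)\cong\cL_{\chX}^{d\gamma}[(2-n)d].
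\]
The stack $\Bun_H^\Omega$ classifies $L$ together with $n$ extensions of $L\otimes\Omega_C^{-1/2}$ by $\Omega_C^{1/2}$ and a splitting of their Baer sum. The function $\ev_0$ is zero.

For $n=1$ the extension is split, so $\bigoplus_d\cP_H^d=\cP_{\mathrm{Hecke}}$. This gives (1). For $n=2$ the second extension is the negative of the first, and so has the same underlying vector bundle. Thus $\bigoplus_d\cP_H^d=\cP_{\mathrm{sRS}}$, which gives (2).
\end{proof}

\section{Spherical varieties}

\subsection{Setup}
Let $\chX'$ be an affine spherical variety with weight monoid $\Lambda_\sigma$. Filter $\cO(\chX')=\bigoplus_\gamma V_\gamma$ by the value of $\langle2\rho,\gamma\rangle$. By \cite{Pop}, the associated graded algebra is $R$, and the Rees algebra is finitely generated and nonnegatively graded. It defines a flat $\G_m$-equivariant family over $\A^1=\Spec k[t]$, with fiber $\chX$ at $0$ and fiber $\chX'$ at $1$.

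\subsection{Comparison}

\begin{proof}[Proof of Theorem~\ref{thm:spherical}]
Form the stack of flat sections of this family, relative to $\A^1$. It is affine and almost of finite type over $\LocG\times\A^1$. The direct image to $\LocG$ of its relative dualizing complex over $\A^1$ is a graded $k[t]$-module. We view this as a diagram
\[
\cdots\to F_{n-1}\to F_n\to F_{n+1}\to\cdots
\]
in $\IndCoh(\LocG)$. Base change to $t=1$ and to $t=0$ gives
\[
\colim_nF_n\cong\cL_{\chX'},\qquad
\cone(F_{n-1}\to F_n)\cong\bigoplus_{\langle2\rho,\lambda\rangle=-n}\cL_{\chX}^\lambda .
\]
As in \S\ref{ssec:spectral}, the complex $\bigoplus_nF_n$ is bounded below, and each of its cohomology sheaves is locally finitely generated over a nonnegatively graded algebra. So for each $i$ we have $H^i(F_n)=0$ for $n\ll0$. The images of $F_{-n}$ in $\sC$ therefore tend to zero, and their limit vanishes. Apply $\LL_G^{-1}$, and use Theorem~\ref{thm:main} to identify the graded pieces.
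\end{proof}

\end{document}
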